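\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\rk}{erank}
\DeclareMathOperator{\diam}{diam}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bp}{\mathbf p}
\newcommand{\hp}{\widehat\pi_n}

\title{Minimax and local minimax optimality of the nonparametric maximum likelihood estimator in mixtures of totally positive kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study estimation of a mixture whose kernel is totally positive. This setting contains all power series distributions, all one-parameter exponential families and the $k$-monotone densities. We prove that for every such kernel, every parameter set and every sample size $n$, the nonparametric maximum likelihood estimator (NPMLE) is minimax in the squared Hellinger distance up to a universal constant. Unless the diameter of the model is below $n^{-1/2}$, the minimax risk is of the exact order $\min_k\{k/n+a_k\}$, where $a_k$ is the worst squared error in approximating a mixture with $k$ components. The optimality is also local: around every mixture, with no condition on the mixing distribution, the NPMLE attains either the parametric rate or the minimax rate of a neighborhood of matching radius. As an application, we find the exact rates for count data with a bounded moment of order $s$. They are $n^{-2s/(2s+1)}$ for Poisson mixtures and $(\log n)^2/n$ for Geometric, Negative Binomial and Logarithmic mixtures, and the unconstrained NPMLE attains them.
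\end{abstract}

\section{Introduction}

\subsection{Scope and earlier work on power series mixtures}

A power series distribution (PSD) has mass function $f_\theta(x)=b_x\theta^x/b(\theta)$, $x\in\mathbb N$, where $b(\theta)=\sum_x b_x\theta^x$. Given a sample of size $n$ from a mixture $\pi_0=\int f_\theta\,dQ_0(\theta)$, the standard estimator of $\pi_0$ is the NPMLE $\hp$, which maximizes the likelihood over all mixing distributions. It needs no tuning. The basic theoretical question is whether anything is lost by using it.

Balabdaoui, Besdziek and Wang \cite{BBW}, building on \cite{Patilea}, proved that the squared Hellinger error of $\hp$ is $O_{\mathbb P}((\log n)^3/n)$ when $Q_0$ is compactly supported and some further conditions hold. In their simulations the NPMLE outperformed all its competitors. They asked for minimax lower bounds beyond the Poisson case, and expected each kernel to require its own construction.

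For Poisson mixtures with compactly supported or subexponential $Q_0$, the NPMLE is known to be rate optimal \cite{JPW,PW21}. If $Q_0$ only has a bounded moment of order $s$, Shen and Wu \cite{SW} place the minimax risk between $n^{-2s/(2s+1)}(\log n)^{-11}$ and $n^{-2s/(2s+1)}(\log n)^{8}$. Zhang and Volgushev \cite{ZV} obtain the parametric rate at a fixed finite Poisson or Gaussian mixture when the parameter set is bounded. Guarantees for other exponential families are given in \cite{Zhang}.

\subsection{Rates in other mixture models}

For Gaussian location mixtures, sharp results are recent. Chen and Wu \cite{CW} determined the minimax rate under compact support. Minimax optimality of the NPMLE is established by Hundrieser and Manole \cite{HM} and, for multivariate subgaussian mixing distributions, by Wang and Li \cite{WL}. For monotone and $k$-monotone densities, see \cite{Birge,GW}. Each of these results concerns a particular kernel.

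There is a reason for this. General bounds for maximum likelihood involve an entropy integral, which can exceed the minimax rate, and the loss can be real \cite{BM}. Convexity of the model does not prevent it, even with Gaussian noise \cite{Chatterjee,PN}. Optimality is therefore usually proved by computing an upper and a lower bound separately and observing that they agree.

Two other lines of work are close to ours. Polyanskiy and Wu \cite{PW20} measure the complexity of a mixture model by the number of components needed to approximate its members, and compare it with the number of atoms of the NPMLE; see also \cite{HSW}. Baraud and Birg\'e \cite{BB16,BB18} obtain adaptive and robust risk bounds, up to logarithmic factors, near densities relative to which all likelihood ratios have simple level sets. We use finite mixtures in this role.

\subsection{Main results and organization}

We show that one structural property, total positivity, makes the NPMLE optimal. This property has long been used to prove identifiability and uniqueness in mixture models \cite{LR}. Here it serves to turn any large error of the NPMLE into a submodel on which every estimator makes a comparable error. No entropy has to be computed, and the constants do not depend on the kernel. We are not aware of an earlier result of this kind.

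Section~\ref{sec:main} states and proves the global result (Theorem~\ref{global}) and the local one (Theorem~\ref{local}). Section~\ref{sec:psd} gives the exact rates for heavy-tailed mixtures of PSDs, and Section~\ref{sec:disc} discusses what remains open. Auxiliary proofs are in the appendices.

\section{The optimal rate in the Hellinger distance}\label{sec:main}

\subsection{Assumptions and notation}

Let $\mathcal X,\Theta\subseteq\R$ be Borel sets. Let $f_\theta$, $\theta\in\Theta$, be jointly measurable probability densities with respect to a $\sigma$-finite measure $\mu$ on $\mathcal X$. Write $\M$ for the set of all mixtures $\int f_\theta\,dQ(\theta)$, $\M_k$ for those with at most $k$ components, and $\C=\{a\pi:a\ge0,\ \pi\in\M\}$. The observations $X_1,\dots,X_n$ are i.i.d. We make two assumptions throughout.

\medskip\noindent\textbf{Assumption (TP).} $\det(f_{\theta_j}(x_i))_{i,j\le k}\ge0$ for all $k$, all $x_1<\dots<x_k$ and all $\theta_1<\dots<\theta_k$.

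\medskip\noindent\textbf{Assumption (ML).} $\hp$ is a measurable $\M$-valued estimator such that, almost surely, $0<\hp(X_i)<\infty$ for all $i$ and
\[
\sup_{\theta\in\Theta}\sum_{i=1}^n\frac{f_\theta(X_i)}{\hp(X_i)}\le n+1 .
\]

Assumption (TP) holds for every PSD and every one-parameter natural exponential family, with any parameter set. It also holds for the kernels $k(\theta-x)_+^{k-1}/\theta^k$, which generate the $k$-monotone densities; see \cite{Karlin}. Any maximizer with positive and finite likelihood satisfies (ML), with $n$ in place of $n+1$, as one sees by differentiating in the direction of $f_\theta$. Thus (ML) covers the NPMLE and its usual numerical approximations. For existence, see \cite{Lindsay} and \cite[Theorem 2.1]{BBW}.

The letters $c,C$ denote positive universal constants, which may change from line to line. The norm $\|\cdot\|$ is Euclidean, operations on vectors are coordinatewise, and $0/0=0$. For nonnegative functions, and likewise for vectors, put
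\[
h^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2,\qquad \Delta(p,q)=\int\frac{(p-q)^2}{p+q},\qquad\text{so that}\quad 2h^2\le\Delta\le4h^2 .
\]

A matrix is called TP if all its minors are nonnegative. We need three classical facts. The first two can be found in \cite{Karlin,Pinkus}, and the third is from \cite{Richter}.
\begin{itemize}
\item[(F1)] Products of TP matrices are TP. Every TP matrix is a limit of matrices whose minors are all strictly positive.
\item[(F2)] If $\Gamma$ is TP, then $\Gamma\alpha$ has at most as many sign changes as $\alpha$, zeros being ignored. If the two numbers are equal and $\Gamma\alpha\ne0$, the first nonzero entries of $\alpha$ and $\Gamma\alpha$ have the same sign.
\item[(F3)] The integrals of finitely many $Q$-integrable functions can be reproduced by a finitely supported probability measure.
\end{itemize}

\subsection{The global and local rates}

Let $\diam(\M)$ be the Hellinger diameter of $\M$, and define
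\[
K_n=\min_{k\ge1}\Big\{k+n\sup_{\pi\in\M}h^2(\pi,\M_k)\Big\},\qquad \rho_n=\min\Big\{\frac{K_n}{n},\ \diam(\M)^2\Big\}.
\]

\begin{theorem}\label{global}
There are universal constants $c,C$ such that for all $n\ge1$,
\[
c\rho_n\le\inf_{\widetilde\pi}\sup_{\pi\in\M}\E_\pi h^2(\widetilde\pi,\pi)\le\sup_{\pi\in\M}\E_\pi h^2(\hp,\pi)\le C\rho_n ,
\]
where the infimum is over all estimators.
\end{theorem}

So the minimax risk is found by charging $1/n$ per component and adding the approximation error, with no logarithmic factor. The NPMLE achieves this balance without selecting $k$.

For very large models, such as all Poisson mixtures, $\rho_n$ does not tend to zero. We then need a statement about each individual $\pi_0\in\M$, and we now define the quantity that governs it.

We first cut the sample space into $n$ cells of $\pi_0$-probability $1/n$. To allow for atoms, attach an independent uniform variable to each observation and order $\mathcal X\times[0,1]$ lexicographically. If $F_0$ is the distribution function of $\pi_0$, the cells $B_1<\dots<B_n$ are the preimages of $[0,1/n],(1/n,2/n],\dots,(1-1/n,1]$ under the map $(x,u)\mapsto(1-u)F_0(x-)+uF_0(x)$. The estimator does not use these cells. For a nonnegative integrable function $p$, let
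\[
p^\flat=\Big(n\int_{B_\ell}p\Big)_{\ell\le n}\in\R^n
\]
be its vector of expected counts. Thus $\pi_0^\flat=\one=(1,\dots,1)$. Put $h_\flat^2(\pi,\pi')=h^2(\pi^\flat,\pi'^\flat)/n$, so that $h_\flat\le h$.

A \emph{decomposition} of $\pi\in\M$ is a finite list $\bp=(p_1,\dots,p_M)$ in $\C$ with sum $\pi$. It has two information matrices,
\[
I(\bp)=\Big(n\int\frac{p_ip_j}{\pi}\Big)_{i,j},\qquad I^\flat(\bp)=\Big(\sum_{\ell=1}^n\frac{p_i^\flat(\ell)p_j^\flat(\ell)}{\pi^\flat(\ell)}\Big)_{i,j},
\]
and $I^\flat(\bp)\preceq I(\bp)$ by the Cauchy--Schwarz inequality. For a positive semidefinite matrix $J$ with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, define the effective rank $\rk J=\max_kk\min(1,\lambda_k)$. Roughly, $\rk I(\bp)$ counts the combinations of the weights of $p_1,\dots,p_M$ that $n$ observations can resolve.

\begin{definition}
Let $\kappa>0$ be the universal constant fixed in Section~\ref{sec:upper}. The local dimension of $\M$ at $\pi_0$ is
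\[
d_n(\pi_0)=\sup\big\{\rk I^\flat(\bp):\ \bp\text{ decomposes some }\pi\in\M,\ \ \kappa nh^2(\pi,\pi_0)\le\rk I^\flat(\bp)\big\}\in[1,n].
\]
\end{definition}

\begin{theorem}\label{local}
There are universal constants $c,C,C_0$ such that the following holds for all $n\ge1$ and all $\pi_0\in\M$.
\begin{enumerate}
\item[(i)] Let the observations have any density $\pi_*$, not necessarily in $\M$. For all $t\ge0$,
\[
P\Big(h^2(\hp,\pi_*)>C\Big\{h^2(\pi_*,\pi_0)+\frac{d_n(\pi_0)+t}{n}\Big\}\Big)\le e^{-t}.
\]
If $\pi_0\in\M_k$, this also holds with $k\log(en)$ in place of $d_n(\pi_0)$.
\item[(ii)] Let $\mathcal B=\{\pi\in\M:nh^2(\pi,\pi_0)\le C_0d_n(\pi_0)\}$. If $d_n(\pi_0)\ge14$, then
\[
c\,\frac{d_n(\pi_0)}{n}\le\inf_{\widetilde\pi}\sup_{\pi\in\mathcal B}\E_\pi h_\flat^2(\widetilde\pi,\pi)\le\sup_{\pi\in\mathcal B}\E_\pi h^2(\hp,\pi)\le C\,\frac{d_n(\pi_0)}{n}.
\]
\end{enumerate}
\end{theorem}

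If $d_n(\pi_0)<14$, part (i) gives the parametric rate. Otherwise the NPMLE is minimax on $\mathcal B$, even against estimators that know $\pi_0$ and are judged by the weaker loss $h_\flat$. The weaker loss matters. A Hellinger ball can be hard merely because mass may be scattered far in the tail of $\pi_0$, and $h_\flat$ does not see how such mass is arranged. Part (i) also gives, for every totally positive kernel and every $\pi_*$,
\[
\E h^2(\hp,\pi_*)\le C\min_{k\ge1}\Big\{h^2(\pi_*,\M_k)+\frac{k\log(en)}{n}\Big\}.
\]

\subsection{The upper bound for the NPMLE}\label{sec:upper}

We start with the main geometric ingredient. Near a sparse point of a cone generated by a TP matrix, the noise can be fitted only to the extent that the cone contains a large parallelepiped. The proofs of the two propositions and of Lemma~\ref{ratio} are in Appendix~\ref{app:A}.

\begin{proposition}\label{cone}
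Let $\K\subset\R^n$ be the cone generated by the columns of a TP matrix. Let $y$ be a nonnegative combination of at most $m$ columns, $1\le m\le n$. Then there are an integer $N\ge0$ and vectors $v_0,\dots,v_N\in\K$ with the following properties.
\begin{enumerate}
\item $\|v_0+\dots+v_N-y\|^2\le C(m+N)$.
\item $\|\sum_{i=1}^Nt_iv_i\|\ge\|t\|/4$ for all $t\in\R^N$.
\item If a random vector $Z$ satisfies $\E\langle Z,u\rangle^4\le\|u\|^4$ for all $u$, there is a random variable $Y\ge0$ with $\E Y^2\le C(m+N)$ such that
\[
\langle Z,v-y\rangle\le Y\|v-y\|+C(m+N)\qquad\text{for all }v\in\K .
\]
\item If all coordinates of $y$ lie in $[(2n)^{-1/2},1]$, then $N\le Cm\log(en)$.
\end{enumerate}
\end{proposition}

A large parallelepiped can also be found near any point that has no good sparse approximation.

\begin{proposition}\label{sparse}
Let $\K$ be as above and $y_0\in\K$. Let $m$ be the smallest positive integer such that $\|y-y_0\|^2\le m$ for some nonnegative combination $y$ of at most $m$ columns. If $m\ge2$, there are an integer $N\ge m/2$ and a matrix with columns in $\K$ that has $N$ singular values at least $c$, and whose columns sum to a point within distance $C\sqrt N$ of $y_0$.
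\end{proposition}

The next lemma passes between densities and cell counts. Let $q=q_1+\dots+q_m$, where each $q_j$ is a nonnegative multiple of some $f_\theta$, and let $y=q^\flat$. For $p\in\C$ and $v=p^\flat$, put
\[
\psi_p=\frac{p-q}{p+q}\quad\text{on }\{0<p+q<\infty\},\qquad \psi_\ell=\psi_\ell(v)=\frac{v_\ell-y_\ell}{v_\ell+y_\ell}.
\]

\begin{lemma}\label{ratio}
The following properties hold for all $p\in\C$.
\begin{enumerate}
\item The total variation of $\psi_p$ is at most $4m$. The same holds for $(\psi_\ell)$ along the cells with $v_\ell+y_\ell>0$.
\item There is a pseudometric $\delta$ on $\{\ell:y_\ell>0\}$, not depending on $p$, whose sum over consecutive elements is at most $m$, such that
\[
\sup_{B_\ell}\psi_p\le\max(\psi_{\ell_-},\psi_{\ell_+})+2\delta(\ell_-,\ell_+)\qquad\text{if }\ell_-<\ell<\ell_+\text{ and }y_{\ell_\pm}>0 .
\]
If $y_\ell>0$, the same bound holds for $\psi_\ell$.
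\item If $\|y-\one\|^2\le m$, then $nh^2(p,\pi_0)\le C\{h^2(v,\one)+m\}$.
\end{enumerate}
\end{lemma}

We now compare parallelepipeds with the local dimension. The weights $\omega$ below will be used to handle unbounded likelihood ratios.

\begin{lemma}\label{frame}
Suppose that $\|y-\one\|^2\le m$. Let $\omega\in\{1,2,\dots\}^n$ satisfy $\tau:=\sum_\ell(\omega_\ell-1)\le n$, and let $B,N\ge1$. Suppose that $p_1,\dots,p_M\in\C$, that $v=\sum_jp_j^\flat$ satisfies $\|(v-\one)/\sqrt\omega\|^2\le BN$, and that the matrix with columns $p_j^\flat/\sqrt\omega$ has $N$ singular values at least $1/B$. Then, with $C_B$ depending only on $B$,
\[
N\le C_B\max\{d_n(\pi_0),\ \kappa(N+\tau+m)\}.
\]
\end{lemma}

\begin{proof}
Put $B'=1+\sqrt{2B}$. A cell with $v_\ell>B'\omega_\ell$ has $(v_\ell-1)^2/\omega_\ell>2B$, so there are at most $N/2$ such cells. Deleting the corresponding rows leaves at least $N/2$ singular values that are at least $1/B$. Hence the matrix $(\sum_\ell p_i^\flat(\ell)p_j^\flat(\ell)/v_\ell)_{i,j}$ has at least $N/2$ eigenvalues that are at least $1/(B'B^2)$.

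We have $(\sqrt{v_\ell}-1)^2\le\min\{(v_\ell-1)^2,|v_\ell-1|\}\le(v_\ell-1)^2/\omega_\ell+\omega_\ell-1$, and so $2h^2(v,\one)\le BN+\tau$. Since $N,\tau\le n$, the function $p=\sum_jp_j$ has integral $a\in(0,C_B]$. Thus the decomposition $\bp=(p_j/a)_j$ of $\pi=p/a$ satisfies $\rk I^\flat(\bp)\ge N/C_B$. Among unit vectors of $L_2(\mu)$, $\sqrt\pi$ is the closest to $\sqrt p$. By Property 3 of Lemma~\ref{ratio},
\[
nh^2(\pi,\pi_0)\le4nh^2(p,\pi_0)\le C_B(N+\tau+m).
\]
By the definition of $d_n$, either $\rk I^\flat(\bp)\le d_n(\pi_0)$ or $\rk I^\flat(\bp)<\kappa nh^2(\pi,\pi_0)$. The claim follows.
\end{proof}

\begin{lemma}\label{approx}
If $\kappa$ is below a universal threshold, there are $m\le\min\{n,Cd_n(\pi_0)\}$ and $q\in\C$ with at most $m$ components such that $\|q^\flat-\one\|^2\le m$.
\end{lemma}

\begin{proof}
By (F3), $\one$ lies in the cone generated by finitely many vectors $f_\theta^\flat$. Ordered by $\theta$, these form a TP matrix, because its minors are integrals of the determinants in (TP). Take $m$ and $y=q^\flat$ from Proposition~\ref{sparse} with $y_0=\one$. Clearly $m\le n$. If $m\ge2$, Lemma~\ref{frame} with $\omega=\one$ gives $N\le C\max\{d_n(\pi_0),3\kappa N\}$. For small $\kappa$, this implies $m\le2N\le Cd_n(\pi_0)$.
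\end{proof}

The outer structure of the next proof, a basic inequality for convex models followed by peeling, is standard \cite{vdG,Patilea,BBW}. Proposition~\ref{cone} takes the place of the entropy integral.

\medskip\noindent\textbf{Proof of Theorem~\ref{local}(i).}
Take $m$ and $q$ from Lemma~\ref{approx}, and put
\[
y=q^\flat,\qquad\alpha=\pi_*^\flat,\qquad d=d_n(\pi_0)+m+nh^2(\pi_*,\pi_0).
\]
Note that $\sum_\ell y_\ell\le2n$. Let $n_\ell$ be the number of observations in $B_\ell$, so that $\E n_\ell=\alpha_\ell$. Call a cell \emph{regular} if $1/2\le y_\ell\le2$ and $\alpha_\ell\le2$. Let $G$ be the set of $\ell\in\{2,\dots,n-1\}$ such that $\ell-1$, $\ell$ and $\ell+1$ are regular. Since $h^2(y,\one)+h^2(\alpha,\one)\le d$, we have
\begin{equation}\label{regular}
\sum_{\ell\notin G}(1+y_\ell+\alpha_\ell)\le Cd,\qquad\sum_{\ell\in G}(\alpha_\ell-y_\ell)^2\le Cd,\qquad\sum_{\ell\text{ regular}}\psi_\ell(v)^2\le2\Delta(v,y).
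\end{equation}
For $\ell\in G$, let $\phi_\ell(v)=\max\{\psi_{\ell-1}(v),\psi_{\ell+1}(v)\}$.

\smallskip\emph{Step 1: the basic inequality.} Let $v=\hp^\flat$. We have $(p-q)/(p+q)\ge(1-q/p)/2$ whenever $p>0$. So (ML) and $\int q\le2$ give
\[
\sum_i\psi_{\hp}(X_i)\ge\frac12\sum_\ell(v_\ell-y_\ell)-1 .
\]
By Property 2 of Lemma~\ref{ratio}, the left side is at most $\sum_Gn_\ell\phi_\ell(v)+T$, where
\[
T=2\sum_{\ell\in G}n_\ell\,\delta(\ell-1,\ell+1)+\sum_{\ell\notin G}n_\ell .
\]
The variable $T$ is a sum of i.i.d. terms in $[0,2]$, and $\E T\le Cd$. Hence $\E e^T\le e^{Cd}$. Next, use Property 1 of Lemma~\ref{ratio}, then \eqref{regular} and the identity $2\sum_\ell y_\ell\psi_\ell=\sum_\ell(v_\ell-y_\ell)-\Delta(v,y)$. This gives
\[
\sum_G\alpha_\ell\phi_\ell\le\sum_G\alpha_\ell\psi_\ell+16m\le\frac12\sum_\ell(v_\ell-y_\ell)-\frac12\Delta(v,y)+C\sqrt{d\,\Delta(v,y)}+Cd .
\]
Combining these bounds, we obtain
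\begin{equation}\label{basic}
\frac14\Delta(\hp^\flat,y)\le\sum_{\ell\in G}(n_\ell-\alpha_\ell)\phi_\ell(\hp^\flat)+T+Cd .
\end{equation}

\emph{Step 2: splitting a Hellinger ball.} Let $A\ge16$ be a large universal constant, to be chosen in Step 3. Until then, $c$ and $C$ depend neither on $A$ nor on $\kappa$. For $r^2\ge A^3d$, let $V_r=\{\pi^\flat:\pi\in\M,\ \Delta(\pi^\flat,y)\le r^2\}$. To each $v\in V_r$ attach the weights
\[
\omega_\ell=1+\lfloor(v_\ell+y_\ell)/A\rfloor .
\]
A regular cell with $\omega_\ell>1$ has $\psi_\ell\ge3/4$, and hence $v_\ell+y_\ell\le2(v_\ell-y_\ell)^2/(v_\ell+y_\ell)$. For the irregular cells, use \eqref{regular} and $v_\ell+y_\ell\le(v_\ell-y_\ell)^2/(v_\ell+y_\ell)+4y_\ell$. Since also $\sum_\ell(v_\ell+y_\ell)\le3n$, we find
\begin{equation}\label{weights}
\tau=\sum_\ell(\omega_\ell-1)\le\min\{3r^2/A,\ n\},\qquad\|(v-y)/\sqrt\omega\|^2\le Ar^2 .
\end{equation}

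We claim that the set $\Omega_r$ of weight vectors that occur satisfies
\begin{equation}\label{count}
\log|\Omega_r|\le Cr^2A^{-1}\log A .
\end{equation}
Cut the regular cells, independently of $v$, into at most $Cd$ runs of consecutive cells, each of $\delta$-diameter at most $1/8$. Given $v$, take in every run the longest initial segment and the longest final segment on which $\psi_\ell\ge1/2$. Let $U$ be the union of these segments and the irregular cells.

By Property 2 of Lemma~\ref{ratio}, a cell with $\psi_\ell\ge3/4$ cannot lie between two cells of its run with $\psi<1/2$. So $\omega=1$ outside $U$. A regular cell with $\psi_\ell\ge1/2$ contributes at least $1/2$ to $\Delta(v,y)$. Hence $|U|\le3r^2$, and $U$ is determined by at most $Cd$ nonnegative integers with sum at most $4r^2$. Given $U$, the vector $\omega-\one$ is determined by at most $3r^2$ nonnegative integers with sum at most $3r^2/A$. The inequality $\binom ab\le(ea/b)^b$ now gives \eqref{count}.

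\smallskip\emph{Step 3: the empirical process.} Fix $\omega\in\Omega_r$, let $V_{r,\omega}$ be the set of $v\in V_r$ with these weights, and put
\[
S_\omega=\sup_{v\in V_{r,\omega}}\sum_{\ell\in G}(n_\ell-\alpha_\ell)\phi_\ell(v).
\]
On a regular cell, $v_\ell+y_\ell\ge\omega_\ell/2$ for all $v\in V_{r,\omega}$. Therefore $|\psi_\ell(v)-\psi_\ell(v')|\le4|v_\ell-v'_\ell|/\sqrt{\omega_\ell}$ for $v,v'\in V_{r,\omega}$.

The vector contraction inequality \cite{Maurer} states that $\E\sup_v\sum_i\varepsilon_ig_i(v)\le\sqrt2\,\E\sup_v\sum_{i,j}\varepsilon_{ij}\Phi_{ij}(v)$ whenever $|g_i(v)-g_i(v')|\le\|\Phi_i(v)-\Phi_i(v')\|$, the $\varepsilon$'s being independent random signs. Together with symmetrization, it gives
\[
\E S_\omega\le C\,\E\sup_{v\in V_{r,\omega}}\big\langle Z,(v-y)/\sqrt\omega\big\rangle,\qquad\langle Z,u\rangle=\sum_{i:\,\ell_i\in G}(\varepsilon_{i1}u_{\ell_i-1}+\varepsilon_{i2}u_{\ell_i+1}),
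\]
where $\ell_i$ is the cell of the $i$th observation. Since $\alpha_\ell\le2$ on $G$, we have $\E\langle Z,u\rangle^4\le C\|u\|^4$.

It suffices to bound the supremum over finite subsets of $V_{r,\omega}$. By (F3), finitely many values of $\theta$ are enough to represent $q$ and such a subset. Apply Proposition~\ref{cone} to the corresponding columns $f_\theta^\flat/\sqrt\omega$ and the point $y/\sqrt\omega$. If the resulting $N$ exceeds $m$, then Lemma~\ref{frame} applies with a universal $B$, by Properties 1 and 2. So in all cases $N\le C(d+\kappa\tau)$, provided that $\kappa$ is small. Property 3 and \eqref{weights} yield
\[
\E S_\omega\le C\big\{\sqrt A\,r\sqrt{d+\kappa r^2/A}+d+\kappa r^2/A\big\}\le C(A^{-1}+\sqrt\kappa)\,r^2 .
\]

We have $|\phi_\ell|\le1$, and $\sum_G\alpha_\ell\phi_\ell^2\le8r^2$ by \eqref{regular}. Talagrand's inequality, in the form of \cite{Bousquet}, therefore gives
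\[
P\big(S_\omega>2\E S_\omega+C(r\sqrt u+u)\big)\le e^{-u},\qquad u>0 .
\]
Take $u=c_1r^2$, with $c_1$ so small that $C(r\sqrt u+u)\le r^2/32$. Then fix $A$ so large and $\kappa$ so small that $2\E S_\omega\le r^2/32$ and $\log|\Omega_r|\le c_1r^2/2$. The union bound gives
\begin{equation}\label{tail}
P\Big(\max_{\omega\in\Omega_r}S_\omega>r^2/16\Big)\le e^{-c_1r^2/2}.
\end{equation}

\emph{Step 4: peeling.} If $r^2/2<\Delta(\hp^\flat,y)\le r^2$, then by \eqref{basic} either the event in \eqref{tail} occurs or $T>r^2/16-Cd$. Sum these probabilities over $r^2=2^jC_1(d+t)$, $j\ge1$, with $C_1$ large. It follows that $\Delta(\hp^\flat,y)\le C_1(d+t)$ with probability at least $1-e^{-t}$. Property 3 of Lemma~\ref{ratio} and the triangle inequality give the first assertion.

Finally, let $\pi_0\in\M_k$. We may assume that $k\le n$. Repeat the argument with $q=\pi_0$, $m=k$ and $d=k\log(en)+nh^2(\pi_*,\pi_0)$. In Step 3 the point $\one/\sqrt\omega$ has coordinates in $[(2n)^{-1/2},1]$, so $N\le Cd$ by Property 4 of Proposition~\ref{cone}. Nothing else changes. \hfill$\Box$

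\subsection{Minimax lower bounds}

Let $\bp$ be a decomposition of $\pi$. For vectors $t$ with $\|t\|_\infty\le1/2$ and $\sum_jt_j\int p_j=0$, put $\pi_t=\pi+\sum_jt_jp_j$. These densities form a submodel $\M(\bp)\subseteq\M$. Write $I=I(\bp)$ and $I^\flat=I^\flat(\bp)$. Since $\pi/2\le\pi_t\le3\pi/2$,
\begin{equation}\label{quad}
\frac1{12}(t-t')^\top I(t-t')\le nh^2(\pi_t,\pi_{t'})\le\frac14(t-t')^\top I(t-t'),
\end{equation}
and the same holds with $I^\flat$ and $h_\flat$. The Kullback--Leibler divergence satisfies $n\,\mathrm{KL}(\pi_t\|\pi)\le t^\top It$.

\begin{lemma}\label{lower}
For every decomposition $\bp$, the following properties hold.
\begin{enumerate}
\item Let $J\in\{I,I^\flat\}$ have $R=\rk J\ge7$. There is a finite set $\mathcal T$ of vectors $t$ as above with $\log|\mathcal T|\ge(R-1)/2$, such that $t^\top Jt\le R/400$ and $(t-t')^\top J(t-t')\ge cR$ for all distinct $t,t'\in\mathcal T$.
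\item If $\rk I\ge7$, the minimax risk in $h^2$ over $\M(\bp)$ is at least $c\,(\rk I)/n$.
\item $K_n\ge c\,\rk I$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:A}.

\medskip\noindent\textbf{Proof of Theorem~\ref{local}(ii).}
The upper bound follows from part (i). For the lower bound, write $d_n=d_n(\pi_0)$. Choose a decomposition $\bp$ of some $\pi$ with $nh^2(\pi,\pi_0)\le d_n/\kappa$ and $R=\rk I^\flat\in[d_n/2,d_n]$. Take $\mathcal T$ from Lemma~\ref{lower} with $J=I^\flat$.

For $t\in\mathcal T$, the version of \eqref{quad} for $h_\flat$ gives $h^2(\pi_t^\flat,\one)\le Cd_n$. By Lemma~\ref{approx} and Property 3 of Lemma~\ref{ratio}, we get $nh^2(\pi_t,\pi_0)\le C_0d_n$ for a universal $C_0\ge1/\kappa$. Now \eqref{quad} bounds the information in the full sample:
\[
t^\top It\le12nh^2(\pi_t,\pi)\le CR .
\]
So there is a universal $\eta\in(0,1]$ such that $n\,\mathrm{KL}(\pi_{\eta t}\|\pi)\le R/400$ for all $t\in\mathcal T$. The densities $\pi_{\eta t}$ belong to the convex set $\mathcal B$, and they are separated by $cR/n$ in $h_\flat^2$. By Fano's inequality \cite{Yu}, any test among them errs with average probability at least $1-(R/400+\log2)/\log|\mathcal T|\ge1/2$. This proves the lower bound. \hfill$\Box$

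\medskip\noindent\textbf{Proof of Theorem~\ref{global}.}
Let $D_n$ be the supremum of $\rk I(\bp)$ over all decompositions of all mixtures. Then $d_n(\pi_0)\le D_n$ for every $\pi_0$. By Theorem~\ref{local}(i), the maximal risk of $\hp$ is at most $C\min\{D_n/n,\diam(\M)^2\}$.

If $D_n\ge14$, Property 2 of Lemma~\ref{lower} gives a matching minimax lower bound. If $D_n<14$, convexity provides two mixtures at squared distance $\frac14\min\{1/n,\diam(\M)^2\}$, and Le Cam's two-point method \cite{Yu} gives the matching bound.

It remains to compare $D_n$ with $K_n$. Property 3 of Lemma~\ref{lower} gives $K_n\ge cD_n$. Conversely, for any $\pi_0$, Lemma~\ref{approx} and Property 3 of Lemma~\ref{ratio} give $m\le CD_n$ and $q$ with at most $m$ components such that $nh^2(q,\pi_0)\le Cm$. Normalizing $q$ at most doubles this distance. (If $q=0$, use any $f_\theta$.) Hence $K_n\le CD_n$. \hfill$\Box$

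\section{Mixtures of power series distributions with heavy tails}\label{sec:psd}

We return to PSDs. Here $\Theta$ is the whole set of $\theta\ge0$ with $b(\theta)<\infty$, so the NPMLE is unconstrained. For $s,L>0$, define
\[
\mathcal P(s,L)=\Big\{\pi\in\M:\sum_xx^s\pi(x)\le L\Big\}.
\]
In this section and in Appendix~\ref{app:B}, constants may depend on $s$, $L$ and the family.

\begin{theorem}\label{heavy}
As $n\to\infty$, the minimax risk in $h^2$ over $\mathcal P(s,L)$ and the maximal risk of the NPMLE over $\mathcal P(s,L)$ are both of the exact order
\begin{enumerate}
\item[(a)] $n^{-2s/(2s+1)}$ for the Poisson family;
\item[(b)] $(\log n)^2/n$ if $(x+2)^{-a}\le b_x\le(x+2)^a$ for some $a>0$ and all $x\in\mathbb N$.
\end{enumerate}
Part (a) also holds for the class of Poisson mixtures with $\int\theta^s\,dQ(\theta)\le L$.
\end{theorem}

Part (a) closes the logarithmic gap in \cite{SW}. Part (b) covers the Geometric and Negative Binomial families, and the Logarithmic family shifted to start at zero. Its rate is faster than the bound of \cite{BBW}, although the mixing distribution may now reach the radius of convergence.

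The upper bounds follow from the next lemma, which reduces the computation of $d_n(\pi_0)$ to linear approximation of the kernel. The rest of the proof is in Appendix~\ref{app:B}.

\begin{lemma}\label{lowrank}
Let $\bp$ be a decomposition, with $p_j=\int f_\theta\,dQ_j$ and $Q=\sum_jQ_j$. Suppose that the functions $g_\theta$ on $\{0,\dots,x_0-1\}$ are measurable in $\theta$, lie in a linear space of dimension $k$, and satisfy $|f_\theta-g_\theta|\le f_\theta$. Then
\[
\rk I^\flat(\bp)\le1+n\pi_0([x_0,\infty))+k+n\int\sum_{x<x_0}|f_\theta(x)-g_\theta(x)|\,dQ(\theta).
\]
\end{lemma}

\begin{proof}
At most $k_1=1+n\pi_0([x_0,\infty))$ cells meet $\{x\ge x_0\}$, and they contribute a matrix of rank at most $k_1$ to $I^\flat$. The other cells contribute at most $F^\top F$, where $F_{xj}=p_j(x)\sqrt{n/\pi(x)}$ for $x<x_0$. Replacing $p_j$ by $g_j=\int g_\theta\,dQ_j$ turns $F$ into a matrix of rank at most $k$. Since $|p_j-g_j|\le\pi$, the squared Frobenius norm of the change is at most the last term in the claim. That term therefore bounds the sum of all but the largest $\lfloor k+k_1\rfloor$ eigenvalues of $I^\flat$. Finally, $\rk I^\flat\le\sum_j\min(1,\lambda_j)$.
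\end{proof}

\section{Discussion and open problems}\label{sec:disc}

In a totally positive mixture model, penalization, sieves and model selection can improve the maximal Hellinger risk of the NPMLE by at most a universal factor. The same is true on the neighborhoods of Theorem~\ref{local}(ii). Lower bounds no longer need a construction adapted to the kernel, since by Theorem~\ref{global} finding the minimax rate is equivalent to a problem of approximation by finite mixtures.

Several questions remain. The constants produced by the proof are large. Our lower bounds concern neighborhoods, and we have not shown that the risk of the NPMLE at $\pi_0$ itself is at least $c\,d_n(\pi_0)/n$. The argument also uses the order of both $\mathcal X$ and $\Theta$, so multivariate mixtures would need a new idea.

\appendix

\section{Proofs of the auxiliary results in Section 2}\label{app:A}

\noindent\textbf{Proof of Proposition~\ref{cone}.}
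If $n\le2m$, take $N=0$, $v_0=y$ and $Y=\|Z\|$. So let $n>2m$. Denote the matrix by $\Gamma$ and its columns by $\gamma_j$.

\smallskip\emph{Step 1: a subspace.} We construct a subspace $\cL\ni y$ of dimension at most $2m$ that contains the columns used by $y$ and has the following two properties. Here $\tilde\gamma_j$ is the component of $\gamma_j$ orthogonal to $\cL$.
\begin{itemize}
\item[(a)] The matrix $(\langle\tilde\gamma_i,\tilde\gamma_j\rangle)_{i,j}$ is TP.
\item[(b)] For every $z\in\cL+\K$, the sequence $(\langle z,\gamma_j\rangle)_j$ has at most $2m$ sign changes.
\end{itemize}
Duplicate each column used by $y$. The matrix remains TP, and the indices of these columns form a set $S$ made of at most $m$ disjoint adjacent pairs.

Suppose first that the columns indexed by such a set $S$ are linearly independent, and let $\cL$ be their span. The matrix $\Sigma=\Gamma^\top\Gamma$ is TP. Apart from its zero rows and columns indexed by $S$, the matrix in (a) is the Schur complement of $\Sigma_{S,S}$. Its minor with rows $S_1$ and columns $S_2$ equals $\det\Sigma_{S\cup S_1,S\cup S_2}/\det\Sigma_{S,S}\ge0$. No sign appears, because in sorting the indices each index outside $S$ passes an even number of elements of $S$. For (b), write $z=\Gamma\alpha$ with $\alpha\ge0$ outside $S$. Then $\alpha$ has at most $2m$ sign changes, and so does $\Sigma\alpha$ by (F2).

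In general, approximate the matrix with duplicated columns by matrices with strictly positive minors, using (F1). Let $\cL$ be a subsequential limit of the corresponding subspaces. Both (a) and (b) pass to the limit.

\smallskip\emph{Step 2: blocks.} Let $\mathcal J=\{j:\tilde\gamma_j\ne0\}$, and rescale the columns so that $\|\tilde\gamma_j\|=1$ on $\mathcal J$. By (a), the correlations $\varrho_{ij}=\langle\tilde\gamma_i,\tilde\gamma_j\rangle$ satisfy
\begin{equation}\label{mult}
0\le\varrho_{ik}\le\varrho_{ij}\varrho_{jk}\qquad\text{for }i\le j\le k\text{ in }\mathcal J .
\end{equation}
Divide $\mathcal J$ into consecutive blocks $b=1,2,\dots$. A new block starts at the first index whose correlation with the first index of the current block is at most $1/2$. By \eqref{mult},
\begin{equation}\label{decay}
\varrho_{ij}>\tfrac12\ \text{ within a block},\qquad\varrho_{ij}\le2^{1-|b-b'|}\ \text{ for }i\in b,\ j\in b' .
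\end{equation}
For a vector $\nu\ge0$, put $a_b(\nu)=\sum_{j\in b}\nu_j$. Then \eqref{decay} implies
\begin{equation}\label{riesz}
\tfrac12\|a(\nu)\|^2\le\Big\|\sum_j\nu_j\tilde\gamma_j\Big\|^2\le5\|a(\nu)\|^2 .
\end{equation}

If $k$ vectors $\tilde\gamma_j$ from one block are $\epsilon$-separated, then \eqref{mult} gives $1/2<(1-\epsilon^2/2)^{k-1}$, and so $k\le1+2/\epsilon^2$. Let $\xi_b=\max_{j\in b}|\langle Z,\tilde\gamma_j\rangle|$. Chaining in $L_4$ \cite[Corollary 2.2.5]{vdVW} yields
\begin{equation}\label{xi}
(\E\xi_b^4)^{1/4}\le1+C\int_0^2(1+2/\epsilon^2)^{1/4}\,d\epsilon\le C .
\end{equation}

\emph{Step 3: counting blocks.} For $z\in\cL$, put $g_b(z)=\min_{j\in b}\langle z,\gamma_j\rangle$. We claim that
\begin{equation}\label{levels}
\#\{b:u\le g_b(z)<2u\}\le15m\qquad\text{for every }u>0 .
\end{equation}
Keep every fifth of these blocks, starting with the first, and let $j_1<\dots<j_k$ be minimizing indices in the blocks kept. By \eqref{decay}, the correlations of any one of these indices with all the others sum to at most $2\sum_{i\ge1}2^{1-5i}=4/31$. Consider
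\[
z'=\sum_{i\text{ even}}\tilde\gamma_{j_i}-\frac{z}{3u}\in\cL+\K .
\]
For even $i$ we have $\langle z',\gamma_{j_i}\rangle\ge1-2/3>0$, and for odd $i$ we have $\langle z',\gamma_{j_i}\rangle\le4/31-1/3<0$. By (b), $k\le2m+1$, which proves \eqref{levels}.

\smallskip\emph{Step 4: the parallelepiped.} Let $\Pi$ be the orthogonal projection onto $\cL$. Let $\nu^*$ solve the nonnegative least squares problem
\[
\min_{\nu\ge0}\ \|\Pi\Gamma\nu-y\|^2+\sum_b(a_b(\nu)-1)^2 .
\]
Put $z=\Pi\Gamma\nu^*-y$, $a^*=a(\nu^*)$ and $g_b=g_b(z)$. The first-order conditions state that $\langle z,\gamma_j\rangle\ge1-a_b^*$ for $j\in b$ and $\langle z,\gamma_j\rangle\ge0$ for $j\notin\mathcal J$, with equality when $\nu_j^*>0$. Hence $a_b^*=(1-g_b)_+$.

Let $\mathcal A=\{b:g_b<1\}$ and $N'=|\mathcal A|$. The vector $\nu$ that represents $y$ has $a(\nu)=0$. Comparing it with $\nu^*$ gives the first inequality below, and the first-order conditions give the second:
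\begin{equation}\label{kkt}
\|z\|^2+\sum_{b\in\mathcal A}g_b^2\le N',\qquad\langle z,y\rangle=\sum_b(1-a_b^*)a_b^*-\|z\|^2\le\frac{N'}4 .
\end{equation}
In particular $\|a^*\|\le2\sqrt{N'}$, and $\|\Gamma\nu^*-y\|^2\le21N'$ by \eqref{riesz}.

By \eqref{levels}, all but at most $15m$ blocks of $\mathcal A$ have $a_b^*>1/2$. Retain every fifth block with this property, starting with the first, and let $N$ be the number retained. Then $N'\le5N+15m$. Let $v_i$ be the sum of $\nu_j^*\gamma_j$ over the $i$th retained block, and let $v_0=\Gamma\nu^*-\sum_{i\ge1}v_i$. This gives Property 1.

Divide $v_1,\dots,v_N$ by their block masses $a_b^*>1/2$ and project them onto $\cL^\perp$. The resulting Gram matrix has diagonal entries at least $1/2$ and off-diagonal row sums at most $4/31$. Its smallest eigenvalue thus exceeds $1/4$, which gives Property 2.

\smallskip\emph{Step 5: the noise.} Let $v=\Gamma\nu$ with $\nu\ge0$, and put $r=\|v-y\|$ and $a=a(\nu)$. By \eqref{riesz}, $\|a\|\le\sqrt2\,r$. By the first-order conditions and \eqref{kkt},
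\[
\sum_bg_ba_b\le\langle z,v\rangle\le r\sqrt{N'}+N'/4 .
\]
Writing $\xi_b=g_b+(\xi_b-g_b)$, we obtain
\[
\langle Z,v-y\rangle\le r\|\Pi Z\|+\sum_b\xi_ba_b\le rY+\frac{N'}4,\qquad Y=\|\Pi Z\|+\sqrt{N'}+\Big(2\sum_b(\xi_b-g_b)_+^2\Big)^{1/2}.
\]
Here $\E\|\Pi Z\|^2\le2m$. By \eqref{xi} and \eqref{kkt}, the blocks in $\mathcal A$ contribute at most $CN'$ to the expectation of the last sum. For the other blocks $g_b\ge1$, and \eqref{xi} and \eqref{levels} give
\[
\sum_{b\notin\mathcal A}\E(\xi_b-g_b)_+^2\le\sum_{b\notin\mathcal A}\frac{\E\xi_b^4}{g_b^2}\le Cm\sum_{i\ge0}4^{-i}.
\]
This proves Property 3.

For Property 4, note that $\gamma_j\ge0$ and $\|\gamma_j\|\ge1$ on $\mathcal J$, so that $g_b(y)\ge(2n)^{-1/2}$ for all $b$. By Property 2 we have $N\le n$. Hence every retained block satisfies $g_b(y)\le2\langle y,\Gamma\nu^*\rangle\le Cn$. Now apply \eqref{levels}, with $y$ in place of $z$, to the $C\log(en)$ dyadic intervals between these two bounds. \hfill$\Box$

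\medskip\noindent\textbf{Proof of Proposition~\ref{sparse}.}
We have $m\le n$ by Carath\'eodory's theorem. Apply Proposition~\ref{cone} at $y$. If it returns $N\ge m$, we are done, so suppose that $N<m$. Let $F(k)$ be the smallest squared distance from $y_0$ to a nonnegative combination of at most $k$ columns.

We first show that $F(k_1)\le m/8$ for some $k_1\le C_2m$, with $C_2$ universal. Let $Z$ be standard Gaussian, let $0<\sigma\le1$, and let $y_0+u$ be the projection of $y_0+\sigma Z$ onto $\K$. Then $\|u\|^2\le\sigma\langle Z,u\rangle$. Property 3 of Proposition~\ref{cone} gives $\E\langle Z,u\rangle\le C(m\,\E\|u\|^2)^{1/2}+Cm$. Hence
\[
\E\langle Z,u\rangle\le Cm,\qquad\E\|u\|^2\le C\sigma m .
\]
Let $D$ be the dimension of the smallest face of $\K$ that contains $y_0+u$. The divergence of the projection equals $D$ almost everywhere, so Stein's identity gives $\E\langle Z,u\rangle=\sigma\E D$; see Meyer and Woodroofe \cite{MW}. By Carath\'eodory's theorem, $F(D)\le\|u\|^2$. Markov's inequality with a small universal $\sigma$ now gives the claim.

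Put $\beta=1/(8C_2)$, and let $k$ minimize $F(k)+\beta k$. The minimum is at most $m/4$. For $k<m$ we have $F(k)\ge F(m-1)>m-1$, so the minimizer satisfies $k\ge m$. An optimal combination $y'$ has exactly $k$ positive weights, and hence $y_0-y'$ is orthogonal to its columns. Let $H$ be the matrix of these $k$ weighted columns, which sum to $y'$. Since $\|y'-y_0\|^2\le m/4$, it suffices to show that $H$ has at least $k/2$ singular values that are at least $\sqrt\beta/2$.

We use a vertex argument in the manner of \cite{BF}. If the claim fails, then $\|Ht\|^2\le\beta\|t\|^2/4$ on a subspace of dimension greater than $k/2$. A vertex $t$ of the intersection of this subspace with $[-1,1]^k$ has more than $k/2$ coordinates equal to $\pm1$. After changing the sign of $t$ if necessary, more than $k/4$ of them equal $-1$. Then $y'+Ht$ is a nonnegative combination of fewer than $3k/4$ columns, with squared error at most $F(k)+\beta k/4$. This contradicts the choice of $k$. \hfill$\Box$

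\medskip\noindent\textbf{Proof of Lemma~\ref{ratio}.}
Any ordered list of point evaluations and cell integrals, applied to $f_{\theta_1},\dots,f_{\theta_k}$ with $\theta_1<\dots<\theta_k$, produces a TP matrix. By (F3), we may therefore use (F2) for arbitrary $p\in\C$.

1. For $t\in(-1,1)$, the function $\psi_p-t$ has the sign of $(1-t)p-(1+t)q$. The latter has at most $m$ negative coefficients, and hence at most $2m$ sign changes. Integrating the number of crossings over $t$ gives the bound $4m$. The proof for $(\psi_\ell)$ is the same.

2. Put $\beta_j(\ell)=q_j^\flat(\ell)/y_\ell$ and $\delta(\ell,\ell')=\frac12\sum_j|\beta_j(\ell)-\beta_j(\ell')|$. Let $w=\max_\pm v_{\ell_\pm}/y_{\ell_\pm}$. For $a>0$, the function $p-aq_j$ has at most one negative coefficient. By (F2), it cannot show the sign pattern $(-,+,-)$; this is the two-crossing property of mixtures, cf.\ \cite{Shaked}. Its integrals over $B_{\ell_-}$ and $B_{\ell_+}$ are negative whenever $a\min_\pm\beta_j(\ell_\pm)>w$. Therefore
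\begin{equation}\label{twocross}
p(x)\min_\pm\beta_j(\ell_\pm)\le w\,q_j(x)\qquad\text{for }x\in B_\ell\text{ with }p(x)<\infty .
\end{equation}
Summing over $j$ gives $(1-\delta)p\le wq$ there, with $\delta=\delta(\ell_-,\ell_+)$. The claim is trivial if $\delta=1$. Otherwise,
\[
\psi_p(x)\le\frac{w-1+\delta}{w+1-\delta}\le\frac{w-1}{w+1}+2\delta ,
\]
which is the required bound. It also holds for $\psi_\ell$, which is the mean of $\psi_p$ on $B_\ell$ with weight $p+q$. Finally, integrating \eqref{twocross} with $p=q$ gives $\beta_j(\ell)\ge\min_\pm\beta_j(\ell_\pm)$. So each $\beta_j$ is unimodal and has total variation at most $2$. The sum of $\delta$ over consecutive elements is therefore at most $m$.

3. Let $o_\ell\le2$ be the oscillation of $\psi_p$ on $B_\ell$, so that $\sum_\ell o_\ell\le4m$. Splitting $\psi_p$ on each cell into its mean and the remainder gives
\[
n\Delta(p,q)=n\int\psi_p^2\,(p+q)\le\Delta(v,y)+\sum_\ell(v_\ell+y_\ell)o_\ell^2 .
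\]
Now use $v_\ell\le2+2(\sqrt{v_\ell}-1)^2$, the same bound for $y_\ell$, and $2h^2(y,\one)\le m$. This gives $nh^2(p,q)\le C\{h^2(v,\one)+m\}$. The case $p=\pi_0$ reads $nh^2(\pi_0,q)\le Cm$, and the triangle inequality finishes the proof. \hfill$\Box$

\medskip\noindent\textbf{Proof of Lemma~\ref{lower}.}
1. Write $R=(k+1)\sigma^2$ with $\sigma^2=\min\{1,\lambda_{k+1}(J)\}$, so that $k\ge R-1\ge6$. In the span of the first $k+1$ eigenvectors, choose a $k$-dimensional subspace on which $\sum_jt_j\int p_j=0$. Give it the Euclidean norm $|t|=(t^\top Jt)^{1/2}/\sigma\ge\|t\|$, and let $\zeta$ be standard Gaussian for this norm.

The coordinates of $\zeta$ have variances at most $1$, with sum at most $k$. \v Sid\'ak's inequality \cite{Sidak} and Chebyshev's inequality give
\begin{equation}\label{sidak}
P(\|\zeta\|_\infty\le20)\ge\prod_jP(|\zeta_j|\le20)\ge\prod_j\Big(1-\frac{\E\zeta_j^2}{400}\Big)\ge e^{-k/300}.
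\end{equation}
Since $P(|\zeta|>2\sqrt k)\le e^{-k/2}$, the set $\{\|\zeta\|_\infty\le20,\ |\zeta|\le2\sqrt k\}$ has probability at least $e^{-k/2}$. A ball of radius $\sqrt k/5$ has probability at most $(e/25)^{k/2}\le e^{-k}$. So the set contains at least $e^{k/2}$ points that are $\sqrt k/5$-separated. Dividing them by $40$ gives $\mathcal T$.

2. This follows from Property 1 with $J=I$, from \eqref{quad} and from Fano's inequality.

3. Take $J=I$. Since $K_n\ge1$, we may assume that $R$, and hence $k$, exceeds a large universal constant. The random function $W=\sqrt n\sum_j\zeta_jp_j/(\sigma\pi)$ is standard Gaussian in a $k$-dimensional subspace of $L_2(\pi)$. Put $k_0=\lfloor k/300\rfloor$. Cut $\mathcal X\times[0,1]$ into $2k_0$ intervals, on each of which $\int\E W^2\,\pi=k/(2k_0)$.

Let $\chi$ be a function that is constant on each interval, with values $\pm1$ on $k_0$ of them and $0$ on the others. The variable $Y_\chi=\|(\chi W)_-\|_{L_2(\pi)}$ is a $1$-Lipschitz function of $\zeta$, and $\E Y_\chi^2=k/4$ by symmetry. Gaussian concentration gives $P(Y_\chi\le\sqrt k/4)\le e^{-k/40}$ for large $k$. There are at most $3^{2k_0}\le e^{k/100}$ functions $\chi$. In view of \eqref{sidak}, some $\zeta$ has $\|\zeta\|_\infty\le20$ and $Y_\chi>\sqrt k/4$ for all $\chi$. Put $t=\zeta/40$.

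Let $\pi'\in\M_i$ with $i\le k_0/2$. By (F2), $\pi'-\pi$ has at most $k_0$ sign changes, so $\chi(\pi'-\pi)\ge0$ almost everywhere for some $\chi$. Wherever $\chi W<0$, the value of $\pi$ lies between those of $\pi'$ and $\pi_t$. Hence
\[
nh^2(\pi_t,\pi')\ge\frac n{12}\int_{\{\chi W<0\}}\frac{(\pi_t-\pi)^2}{\pi}\ge c\,\sigma^2Y_\chi^2\ge cR .
\]
Thus $i+nh^2(\pi_t,\M_i)\ge cR$ for every $i\ge1$. \hfill$\Box$

\section{Proof of Theorem~\ref{heavy}}\label{app:B}

Both upper bounds use the following approximation. Let $u\ge1$ be an integer, and suppose that $|x-x_1|\le w$ and $|\log(\theta/\theta_1)|\le u/w$. In $f_\theta(x)$, replace the factor $\exp\{(x-x_1)\log(\theta/\theta_1)\}$ by the first $8u$ terms of its Taylor series. The resulting functions $g_\theta$ lie in a space of dimension at most $8u$, and
\begin{equation}\label{taylor}
|f_\theta(x)-g_\theta(x)|\le\frac{e^uu^{8u}}{(8u)!}f_\theta(x)\le e^{-u}f_\theta(x).
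\end{equation}
In all the classes considered, $\pi_0([x,\infty))\le Cx^{-s}$ for $x>0$.

\medskip\noindent\textbf{Upper bound in (a).}
Let $R=\lceil n^{1/(2s+1)}\rceil$ and $x_0=R^2$, so that $n\pi_0([x_0,\infty))\le CR$. Consider a decomposition of $\pi=\int f_\theta\,dQ$ as in Lemma~\ref{lowrank}, and put $H=nh^2(\pi,\pi_0)$. As in \cite{SW}, we use a quadratic partition, here $\mathcal W_i=\{i^2,\dots,i^2+2i\}$ for $i\ge0$. The Poisson tail bounds give $f_\theta(\mathcal W_i)\le Ce^{-2|\sqrt\theta-i|}$. Define
\[
M_i=n\int e^{-|\sqrt\theta-i|}\,dQ(\theta),\qquad u_i=\lceil\log(e+M_i)\rceil .
\]

We choose $g_\theta$ separately on each window with $i<R$. If $u_i\ge i/2$, take $g_\theta=f_\theta$ on $\mathcal W_i$. Otherwise, use \eqref{taylor} with $x_1=\theta_1=i^2$, $w=2i$ and $u=8u_i$ when $|\sqrt\theta-i|\le u_i$, and take $g_\theta=0$ for all other $\theta$. In both cases the window requires dimension at most $Cu_i$. It contributes at most $CM_ie^{-u_i}\le C$ to the error term in Lemma~\ref{lowrank}. Therefore $\rk I^\flat\le C\sum_{i<R}u_i$.

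For every set $S$ we have $\pi(S)\le2\pi_0(S)+4h^2(\pi,\pi_0)$. Hence, for $l\ge1$,
\[
\sum_{i\ge l}M_i\le Cn\{e^{-l/2}+Q([l^2/4,\infty))\}\le Cn\{e^{-l/2}+\pi([l^2/8,\infty))\}\le C(nl^{-2s}+H).
\]
For $l<R$, Jensen's inequality gives $\sum_{l\le i<2l}u_i\le Cl\{\log(eR/l)+\log(e+H/R)\}$. Sum this over dyadic $l$, and note that $u_0\le C\log(en)\le CR$. We get $\rk I^\flat\le CR\log(e+H/R)$. If $\kappa H\le\rk I^\flat$, this forces $\rk I^\flat\le CR$. So $d_n(\pi_0)\le CR$, and Theorem~\ref{local}(i) applies.

\medskip\noindent\textbf{Lower bound in (a).}
Let $Q$ put mass $1/n$ at each of the points $\theta_j=(Aj)^2$, $j=1,\dots,k$, and the remaining mass at $0$. Decompose the mixture $\pi$ into its components, and let $S_i=\{x:|\sqrt x-Ai|<A/2\}$. If $A$ is a large constant, the matrix $(f_{\theta_j}(S_i))_{i,j\le k}$ differs from the identity by a matrix whose absolute row and column sums are at most $1/2$. For vectors $t$ supported on these $k$ components,
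\[
t^\top It\ge\sum_{i=1}^k\frac{(\sum_jt_jf_{\theta_j}(S_i))^2}{n\pi(S_i)}\ge\frac{\|t\|^2}6 .
\]
So $\rk I\ge k/6$. The moments of order $s$ of both $Q$ and $\pi$ are at most $Ck^{2s+1}/n$. This is at most $L/2$ for $k=\lfloor cn^{1/(2s+1)}\rfloor$. Then $\M(\bp)$ lies in both classes, and Property 2 of Lemma~\ref{lower} gives the result.

\medskip\noindent\textbf{Upper bound in (b).}
Here $\Theta\subseteq[0,1]$. Let $x_0=\lceil n^{1/s}\rceil$ and $u=\lceil C\log n\rceil$, and take $g_\theta(0)=f_\theta(0)$. On each dyadic window $[l,2l)\cap[1,x_0)$, use \eqref{taylor} with $x_1=w=l$ and $\theta_1=1$ if $\theta\ge e^{-u/l}$. For smaller $\theta$ take $g_\theta=0$, noting that $f_\theta(x)\le C(x_0+2)^ae^{-u}$ there. If the constant in $u$ is large, then $\sum_{x<x_0}|f_\theta(x)-g_\theta(x)|\le1/n$ for all $\theta$. The total dimension is at most $C(\log n)^2$. So $d_n(\pi_0)\le C(\log n)^2$ by Lemma~\ref{lowrank}.

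\medskip\noindent\textbf{Lower bound in (b).}
Let $n$ be large, and put
\[
\epsilon=n^{-1/(6a+2s+13)},\quad\Lambda=\log(1/\epsilon),\quad k=\lfloor\Lambda^2/4\rfloor,\quad z_j=\tanh(j/\Lambda),\quad\theta_j=\frac{z_j}{1-\epsilon},
\]
for $j=1,\dots,k$. Then $1-z_j\ge\sqrt\epsilon$, and so $\theta_j\le1-\epsilon$. It follows that $b(\theta_j)\le C\epsilon^{-a-1}$ and $\sum_xx^sf_{\theta_j}(x)\le C\epsilon^{-a-s-1}$. Give mass $w=\epsilon^{a+s+2}$ to each $\theta_j$ and the remaining mass to $0$. The decomposition into components then satisfies $\M(\bp)\subseteq\mathcal P(s,L)$.

By Cauchy's determinant formula, the distance in $\ell_2(\mathbb N)$ from $(z_i^x)_x$ to the span of the other sequences $(z_j^x)_x$ equals
\[
(1-z_i^2)^{-1/2}\prod_{j\ne i}\Big|\frac{z_i-z_j}{1-z_iz_j}\Big|\ge\prod_{j\ge1}\tanh^2(j/\Lambda)\ge\exp\Big(2\Lambda\int_0^\infty\log\tanh u\,du\Big)\ge\epsilon^3 ,
\]
since the integral exceeds $-3/2$. We also have $\pi(x)\le1$ and $b_x\ge c\,\epsilon^a(1-\epsilon)^x$. So, for vectors $t$ supported on the $k$ components with $\theta_j>0$,
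\[
t^\top It\ge c\,nw^2\epsilon^{2a}\sum_x\Big(\sum_j\frac{t_jz_j^x}{b(\theta_j)}\Big)^2\ge\frac{c\,n\,\epsilon^{6a+2s+12}}{k}\|t\|^2\ge\|t\|^2 .
\]
Thus $\rk I\ge k\ge c(\log n)^2$, and Property 2 of Lemma~\ref{lower} completes the proof. \hfill$\Box$

\end{document}
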